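\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}
\title[The error term in the discretised projection theorem]{The error term in the discretised projection theorem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\spa}{span}
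\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $1/2<s<1$, and let $A\subset[0,1]$ be a $(\delta,1/2)$-set with $\sim\delta^{-1/2}$ points. For how many $\delta$-separated $t\in[0,1]$ can $A+tA$ be covered by $\delta^{-s}$ intervals of length $\delta$? The Szemer\'edi--Trotter theorem predicts $O(\delta^{1-2s})$, and the bound $O_\epsilon(\delta^{1-2s-\epsilon})$ is known. We prove that the largest possible number lies between
\[ \delta^{1-2s}\exp\big(c(\log\tfrac1\delta)^{1/2}\big)\quad\text{and}\quad\delta^{1-2s}\exp\big((\log\tfrac1\delta)^{2/3+o(1)}\big). \]
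In particular, the prediction fails by more than any power of $\log(1/\delta)$.

The upper bound combines an entropy argument with a popular-sums version of Mann's theorem. It also gives a self-contained proof of a discretised Ren--Wang projection theorem, with an explicit error term.
\end{abstract}

\maketitle

\section{Introduction}

Write $\pi_t(x,y):=x+ty$. Ren and Wang \cite{RW}, building on work of Orponen and Shmerkin \cite{OS1}, proved that a Borel set $P\subset\R^2$ of Hausdorff dimension one satisfies
\begin{equation}\label{rw} \dim\{t:\dim\pi_t(P)<s\}\le 2s-1,\qquad 1/2\le s\le1. \end{equation}
This sharpens theorems of Kaufman \cite{Ka} and Bourgain \cite{Bo}. The exponent comes from the finite problem. By the Szemer\'edi--Trotter theorem \cite{ST}, a set of $n$ points has $\lesssim n^{2s-1}$ projections of cardinality at most $n^s$, when $s<1$ and $n$ is large.\footnote{We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ for a constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$. Logarithms are to base $2$, and $N(\cdot,\delta)$ is the $\delta$-covering number.} This paper asks how accurately the finite bound survives at a scale $\delta>0$. The following notion goes back to Katz and Tao \cite{KT}.

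\begin{definition} A $\delta$-separated set $A\subset[0,1]^d$ is a \emph{$(\delta,\alpha)$-set} if every ball of radius $r\ge\delta$ contains $\lesssim(r/\delta)^\alpha$ of its points. It is \emph{full} if $|A|\sim\delta^{-\alpha}$. \end{definition}

Let $A\subset[0,1]$ be a full $(\delta,1/2)$-set, and suppose that $N(A+tA,\delta)\le\delta^{-s}$ for all $t\in E\subset[0,1]$. Orponen \cite{O1} proved that $|E|\lesssim\delta^{-\sigma}$ for some $\sigma(s)<s$, provided that $s<2-\sqrt2$ and $E$ is $\delta^s$-separated. He later reached every $s<1$ and $\sigma>(3s-1)/2$, see \cite{O2}. The best bound we know of follows by point-line duality from the incidence theorem of Demeter and Wang \cite[Theorem 1.1]{DW}, which relies on \cite{RW}. It says that if $E$ is merely $\delta$-separated, then
\begin{equation}\label{dw} |E|\le C_\epsilon\,\delta^{1-2s-\epsilon},\qquad\epsilon>0. \end{equation}
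Arithmetic progressions show that the exponent $2s-1$ is optimal, so what remains is the factor $C_\epsilon\delta^{-\epsilon}$. Our main result replaces it by an explicit sub-polynomial function. The setting above is the case $\alpha=1/2$, $A=B$, $K=\delta^{1/2-s}$.

\begin{thm}\label{main} Let $0<\alpha<1$ and $\kappa:=\min\{\alpha,1-\alpha\}$, and let $\delta>0$ be small enough. Let $A,B\subset[0,1]$ be full $(\delta,\alpha)$-sets, and let $E\subset[0,1]$ be $\delta$-separated. If $N(A+tB,\delta)\le K\delta^{-\alpha}$ for all $t\in E$, then
\[ |E|\le K^{1/\kappa}\exp\big(C_\alpha(\log\tfrac1\delta)^{2/3}(\log\log\tfrac1\delta)^3\big). \]
\end{thm}

One would like to remove the error term altogether, or at least to reduce it to a power of $\log(1/\delta)$, as in Kaufman's bound. This is impossible.

\begin{thm}\label{example} For $1/2<s<1$ there is $c_s>0$ with the following property. For all small $\delta>0$, there are a full $(\delta,1/2)$-set $A\subset[0,1]$, with absolute implicit constants, and a $\delta$-separated set $E\subset[0,1]$ such that $N(A+tA,\delta)\le\delta^{-s}$ for all $t\in E$, and
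\[ |E|\ge\delta^{1-2s}\exp\big(c_s(\log\tfrac1\delta)^{1/2}\big). \]
\end{thm}

The proof of Theorem \ref{main} uses no earlier projection, incidence or sum-product theorem. It also yields the following discretised form of \eqref{rw}, which is due to Ren and Wang with a factor $\delta^\epsilon$ in place of the exponential.

\begin{thm}\label{frostman} Let $0<\sigma<\tau$ and $\sigma+\tau\le2$, and let $\delta>0$ be small enough. Let $P\subset[0,1]^2$ be a full $(\delta,\tau)$-set, and let $E\subset[0,1]$ be a full $(\delta,\sigma)$-set. Then there is $t\in E$ such that
\[ N(\pi_t(P),\delta)\ge\delta^{-(\sigma+\tau)/2}\exp\big(-C_{\sigma,\tau}(\log\tfrac1\delta)^{1/2}(\log\log\tfrac1\delta)^4\big). \]
\end{thm}

\begin{remark} The exponent $1/\kappa$ in Theorem \ref{main} is sharp: take $A=B$ to be a $\delta$-net in an Ahlfors $\alpha$-regular set, and $E=\delta\Z\cap[0,r]$. With a loss of $\delta^{-\epsilon}$, this exponent can also be read from Demeter and O'Regan \cite{DO}. The new part is the error term.

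Two questions are left open. We have not closed the gap between the powers $1/2$ and $2/3$ of $\log(1/\delta)$; we expect $1/2$ to be correct. Also, Theorem \ref{example} does not decide whether $|E|\lesssim\delta^{1-2s}$ under the $\delta^s$-separation assumed in \cite{O1}. \end{remark}

Here is the strategy. Pick a point $(X,Y)$ and a slope $T$ at random. Call a scale $2^{-i}$ active for the fibres if $Y$ branches at that scale, given $X+TY$. Call $2^{-j}$ active for the slopes if $T$ branches there. We show that $X+TY$ is nearly uniform at scale $2^{-c}$ whenever $c$ has many representations as a sum $i+j$ of active indices. Mann's theorem says that densities of sets of integers add under summation. Thus the dimension of the projection is at least that of the fibres plus that of the slopes, which is the Szemer\'edi--Trotter numerology.

The principle that branching forces either entropy growth or uniformity comes from Hochman's inverse theorem \cite{Ho}. Shifted sets of branching scales appear in \cite{Bo,O3}. Slopes which branch at essentially all scales are treated by other methods in \cite{OS2,CSWZ}, and our decomposition of the range of scales is of the kind introduced in \cite{KS}.

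Section \ref{discrete} contains the additive number theory. Theorems \ref{main} and \ref{frostman} are proved in Section \ref{mainProof}, and Theorem \ref{example} in the appendix.

\section{Remarks on a discrete model}\label{discrete}

We begin with a heuristic, which is not used in the proofs. Let $Y,Z$ be random bits. If both $Z$ and $Z+Y \bmod 2$ are independent of $Y$, then $Y$ is constant or $Z$ is uniform. Think of $Y$ as digit $i$ of $y$, and of $Z$ as digit $i+j$ of $x+ty$. Changing digit $j$ of $t$ replaces $Z$ by $Z+Y$. So, if digits $i$ and $j$ are random while digit $i+j$ is biased, then digit $i+j$ shares information with digit $i$ for one of the two slopes. But a digit has only one bit to share. Hence a biased digit should have few representations as a sum $i+j$.

We therefore need a version of Mann's theorem \cite{Ma} which counts popular sums, in the way that Pollard's theorem \cite{Po} does modulo a prime.

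\begin{proposition}\label{mann} Let $\beta,\sigma>0$, $\gamma:=\beta+\sigma\le1$ and $\mu:=\min\{\beta,\sigma\}$. Let $m,R\ge1$ be integers, and let $f_1,f_2\colon\Z\to[0,1]$ be supported in $[0,m)$, with
\[ \sum_{i<z}f_1(i)\ge\beta z-R\quad\text{and}\quad\sum_{i<z}f_2(i)\ge\sigma z-R,\qquad0\le z\le m. \]
Put $r(z):=(f_1*f_2)(z)+(f_1*f_2)(z-1)$ and $\lambda:=\log(2m)$. Then
\begin{equation}\label{mannEq} \sum_{z<m}\min\{1,\lambda r(z)/R\}\ge\gamma m-O(\lambda R/\mu). \end{equation}
\end{proposition}

The even integers show that the second term in $r$ is necessary.

\begin{proof} For sets of non-negative integers, write $A(z):=|A\cap[0,z)|$ and $A*B:=1_A*1_B$.

\emph{Reduction to overlapping sets.} Let $u\in[0,1)$ be uniformly distributed, and let $F$ be the set of $i$ at which $\lfloor u+\sum_{j\le i}f_1(j)\rfloor$ jumps. Then $\PP(i\in F)=f_1(i)$ and $F(z)\ge\beta z-2R$. Round $f_2$ independently to a set $G$. The left hand side of \eqref{mannEq} is concave in $r$, so it suffices to prove \eqref{mannEq} for $1_F$ and $1_G$.

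Let $x:=\lceil8R/(\beta\sigma)\rceil$ and $D:=4\gamma x\sim R/\mu$. We may assume $m\ge2x$. Since $F(x)G(x)\ge\beta\sigma x^2/4\ge2Rx$, some difference occurs at least $R$ times between $F\cap[0,x)$ and $G\cap[0,x)$. So we may translate one of the sets to the right by less than $x$, and arrange that $(F\cap G)(x)\ge R$. This can only decrease the left hand side of \eqref{mannEq}.

\emph{Transforms.} Following Dyson \cite{Dy}, put $A_0:=F\cup G$, $B_0:=F\cap G$, and
\[ A_e:=A_{e-1}\cup(B_{e-1}+e),\qquad B_e:=B_{e-1}\cap(A_{e-1}-e),\qquad e\ge1. \]
Thus each $b\in B_{e-1}\setminus B_e$ is moved to a new element $b+e$ of $A_e$. Sending a new pair $(b+e,b')$ to $(b'+e,b)$ shows that $A_e*B_e\le A_{e-1}*B_{e-1}$, and similarly $A_0*B_0\le F*G$. By induction, $b\in B_{e-1}$ implies $\{b,\dots,b+e-1\}\subset A_{e-1}$. Hence $B_e=\emptyset$ for large $e$, and $A_e\subset A_{e-1}+\{0,1\}$, so that
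\begin{equation}\label{dom} A_e*B_{e-1}\le r. \end{equation}
We claim that
\begin{equation}\label{dens} A_e(z)+B_e(z)\ge\gamma z-D/2,\qquad0\le z\le m. \end{equation}
For $e=0$ this holds because $4R+\gamma x\le D/2$. We induct on $e$, and then on $z$. Step $e$ changes the left hand side only if some moved element satisfies $b<z\le b+e$. In that case $A_e$ contains every integer in $[b,z)$, so \eqref{dens} follows from its validity at $b$, and from $\gamma\le1$.

\emph{Induction on the length.} For $1\le l\le m$ we construct a function $w_l$ supported in $[0,l)$ with
\begin{equation}\label{wl} 0\le w_l\le\min\{1,\log(2l)\,r/R\},\qquad\sum_z w_l(z)\ge\gamma l-2D\log(2l). \end{equation}
The case $l=m$ proves the proposition. For $0\le l<2x$, take $w_l=0$.

Let $l\ge2x$ and $l':=\lceil l/2\rceil$. Let $e\ge1$ be minimal with $B_e(l')<R$. Put $A:=A_e$, and choose $B_e\subset B\subset B_{e-1}$ with $B(l')=R$. List $B\cap[0,l)$ as $b_1<b_2<\cdots$, and set $b_i:=l$ once the list ends. Then $b_R<l/2$ and $b_{R+1}\ge l'$. By \eqref{dens},
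\begin{equation}\label{dens2} A(z)\ge\gamma z-D,\qquad0\le z\le b_{2R}. \end{equation}
Let $a$ minimise $A(z)-\gamma z$ over $0\le z\le l'$. Fix $1\le i\le R$, and put
\[ z_0:=b_i,\qquad z_1:=b_{i+R},\qquad z_k:=\min\{l,b_{i+kR}+a\}\quad(k\ge2), \]
\[ C_i:=\bigcup_{k\ge0}\,[z_k,z_{k+1})\cap(A+b_{i+kR}). \]
The pieces with $k\ge1$ only involve $A\cap[0,l')$. For $k\in\{0,1\}$, the $k$th piece has at least $\gamma(z_{k+1}-z_k)-D$ elements by \eqref{dens2}. For $k\ge2$ it has at least $\gamma(z_{k+1}-z_k)$ elements, by the choice of $a$. So $|C_i|\ge\gamma(l-b_i)-2D$. Different values of $i$ use different elements of $B$, whence $\sum_i1_{C_i}\le A*B\le r$ by \eqref{dom}. Since $C_i\subset[b_i,l)$ and $b_i<l/2$, the function
\[ w_l:=\frac1R\sum_{i=1}^R(w_{b_i}+1_{C_i}) \]
satisfies \eqref{wl}. \end{proof}

\section{Proof of the main theorem}\label{mainProof}

\subsection{Reducing to a local statement} Fix a large integer $n$, and put $W:=\lceil100\log n\rceil$. Let $(X,Y)\in[0,1]^2$ and $T\in[0,1]$ be independent random variables with finitely many values, and let $Z:=X+TY$.

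Given a real random variable $V$ and an offset $u_V$, let $V_j$ be the largest point of the grid $u_V+2^{-j}\Z$ not exceeding $V$. We need offsets for $Y$, $T$, $Z$, and for $X+T_iY$ with $0\le i\le n$. Let $\calI$ be the event that each of these variables lies at distance at least $8\cdot2^{-j-W}$ from its $j$th grid, for all $0\le j\le n$. Averaging over independent uniform offsets, we find offsets such that $\PP(\calI)\ge1-n^{-90}$, and we fix them. On $\calI$, for $W\le j\le n$,
\begin{equation}\label{inside} \text{any interval of length $4\cdot2^{-j}$ containing $V$ determines $V_{j-W}$.} \end{equation}

Let $\ii(U\mid V)$ be the random variable $-\log\PP(U=u\mid V=v)$, evaluated at $(u,v)=(U,V)$. If $\mathcal L(V)$ is a list of at most $2^l$ values, depending on $V$, then clearly
\begin{equation}\label{list} \PP\big(U\in\mathcal L(V)\text{ and }\ii(U\mid V)>l+W\big)\le2^{-W}. \end{equation}
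We will study the random functions
\[ h(a,b):=\ii(Z_a,Y_b\mid T)\quad\text{and}\quad g(y):=\ii(T_y). \]
The next proposition says that $\beta$-dimensional fibres and $\sigma$-dimensional slopes force $(\beta+\sigma)$-dimensional projections.

\begin{proposition}\label{local} With probability at least $1-1/n$, the following holds for all integers $b,y,m\ge0$ with $a:=b+y+m\le n$, and all $\beta,\sigma>0$ with $\beta+\sigma\le1$. If
\[ h(a,b+j)-h(a,b)\ge\beta j\quad\text{and}\quad g(y+j)-g(y)\ge\sigma j-2W,\qquad0\le j\le m, \]
then, with $\mu:=\min\{\beta,\sigma\}$,
\[ h(a,b)-h(a-m,b)\ge(\beta+\sigma)m-O\big(W^4(\sqrt{m/\mu}+1/\mu)\big). \]
\end{proposition}

We first deduce the theorems. In both proofs $2^{-n}\in[\delta,2\delta)$, and $T$ is uniform on $E$.

\begin{proof}[Proof of Theorem \ref{main}] Let $(X,Y)$ be uniform on $A\times B$. Given $T$, $Y$ and $Z_a$, the variable $X$ is confined to an interval of length $2^{-a}$. So the hypotheses on $A$ and $B$ give
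\[ u(a,b):=h(a,b)-\alpha(a+b)\ge-O(1),\qquad0\le a,b\le n. \]
Also $g(n)\ge\log|E|-1$. By \eqref{list}, we can fix an outcome for which the conclusion of Proposition \ref{local} holds, and for which
\[ u(n,0)\le\log K+2W,\qquad g(0)\le W+1,\qquad g(n)-g(y)\le n-y+W\quad(0\le y\le n). \]

Let $J:=\lceil n^{1/3}/W^3\rceil$ and $\sigma_k:=k/J$. For $1\le k<J$, let $y_k$ minimise $g(y)-\sigma_ky$ over $0\le y\le n$, and put $y_J:=n$. The sequence $(y_k)$ is non-decreasing; write $m_k:=y_{k+1}-y_k$. Minimality gives $g(y_1)\le g(0)+\sigma_1y_1$, and $g(y_{k+1})-g(y_k)\le\sigma_{k+1}m_k$ for $k<J-1$. Therefore
\begin{equation}\label{gBound} g(n)\le\sum_{k=1}^{J-1}\sigma_km_k+n/J+O(W). \end{equation}

Suppose that $a-b=y_{k+1}$. Put $\beta:=\alpha-\kappa\sigma_k$ and $\sigma:=2\kappa\sigma_k\le\sigma_k$. Then $\beta+\sigma=\alpha+\kappa\sigma_k\le1$, and $\min\{\beta,\sigma\}\ge\mu_k:=\kappa\min\{\sigma_k,1-\sigma_k\}$. Let $b'$ minimise $h(a,b')-\beta b'$ over $b\le b'\le b+m_k$, so that
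\[ u(a,b)-u(a,b')\ge\kappa\sigma_k(b'-b). \]
By the minimality of $b'$ and $y_k$, Proposition \ref{local} applies to $b'$, $y_k$ and $m:=m_k-(b'-b)$. It gives $u(a,b')-u(a-m,b')\ge\kappa\sigma_km$, up to its error term. Hence the pair $(a',b'):=(a-m,b')$ satisfies $a'-b'=y_k$ and
\[ u(a,b)-u(a',b')\ge\kappa\sigma_km_k-O\big(W^4(\sqrt{m_k/\mu_k}+1/\mu_k)\big). \]

Start from $(n,0)$, and take this step for $k=J-1,\dots,1$. Since $\sum1/\mu_k\lesssim_\alpha JW$, Cauchy--Schwarz bounds the total error by $O_\alpha(W^4\sqrt{nJW}+W^5J)=O_\alpha(n^{2/3}W^3)$. With \eqref{gBound} and $u\ge-O(1)$, this gives
\[ \log K\ge\kappa\log|E|-O_\alpha(n^{2/3}W^3).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{frostman}] Let $(X,Y)$ be uniform on $P$. Then $h(b,b)\ge\tau b-O(1)$ and $g(j)\ge\sigma j-O(1)$. Fix an outcome for which the conclusion of Proposition \ref{local} holds, $g(0)\le W+1$, and $h(n,0)\le\log N(\pi_T(P),\delta)+2W$. Let $\beta:=(\tau-\sigma)/2$, and let $b$ minimise $h(n,b)-\beta b$ over $0\le b\le n$. The proposition, with $y=0$ and $m=n-b$, gives
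\begin{align*} h(n,0)\ge h(n,b)-\beta b&\ge(\tau-\beta)b+(\beta+\sigma)(n-b)-O_{\sigma,\tau}(W^4\sqrt n)\\
&=\tfrac{\sigma+\tau}2\,n-O_{\sigma,\tau}(W^4\sqrt n).\qedhere \end{align*}
\end{proof}

\begin{remark} If the term $\sqrt{m/\mu}$ could be dropped from Proposition \ref{local}, the choice $J\sim\sqrt n$ would give the power $1/2+o(1)$ in Theorem \ref{main}. \end{remark}

\subsection{Finding active scales} We use the Hellinger distance $\dd(\nu,\nu'):=\|\sqrt\nu-\sqrt{\nu'}\|_2$ between probability measures. Its square is jointly convex, does not increase under maps or convolutions, and is at most the relative entropy $\KL(\nu\|\nu')$. In particular, in terms of mutual information,
\begin{equation}\label{hel1} \EE\,\dd^2\big(\law(U\mid V,V'),\law(U\mid V)\big)\le I(U;V'\mid V). \end{equation}
The triangle inequality in $L^2$ gives
\begin{equation}\label{hel2} \int f\,d\nu\le2\int f\,d\nu'+2\,\dd^2(\nu,\nu'),\qquad0\le f\le1. \end{equation}

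We also need a standard concentration bound.

\begin{lemma}\label{chernoff} Let $(\calF_j)$ be a filtration, and let $\chi_j\in[0,1]$ be $\calF_j$-measurable, for $j$ in a finite set. With probability at least $1-n^{-100}$, each of the sums $\sum\chi_j$ and $\sum\EE[\chi_j\mid\calF_{j-W}]$ is at most $2W^2$ plus twice the other. \end{lemma}

\begin{proof} We have $\EE[e^{\pm\chi_j}\mid\calF_{j-W}]\le\exp\big((e^{\pm1}-1)\EE[\chi_j\mid\calF_{j-W}]\big)$. This gives two non-negative supermartingales along each residue class modulo $W$. Each of them ends above $e^W$ with probability at most $e^{-W}$. Now take logarithms and sum over the classes. \end{proof}

\begin{definition} Two intervals of the $j$th grid are \emph{neighbours} if their left endpoints differ by between $2\cdot2^{-j}$ and $8\cdot2^{-j}$, inclusive. A \emph{$j$-cover} is a union of grid intervals which contains at least one interval from every pair of neighbours. The \emph{activity} $\act_j(\nu)$ of a finitely supported probability measure $\nu$ is the least $\nu$-measure of a $j$-cover. \end{definition}

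Activity produces well-separated pairs. More precisely, there are random variables $V^1,V^2$, both with law $\nu$, such that
\begin{equation}\label{couple} \PP\big(2^{-j}\le|V^1-V^2|\le9\cdot2^{-j}\big)\ge\act_j(\nu). \end{equation}
Indeed, as long as two neighbours both carry mass, remove equal masses from them so as to exhaust one. In the end the intervals without mass form a $j$-cover, so the total mass removed is at least $\act_j(\nu)$. Couple each removed pair of masses symmetrically, and couple the remainder to itself.

In the other direction, inactive scales carry little information.

\begin{lemma}\label{code} Let $V\in\{Y,T\}$, let $U$ be a random variable with finitely many values, and put $q_j:=\act_j(\law(V\mid U,V_{j-W}))$. If $0\le j_0\le j_1\le n$, then with probability at least $1-n^{-80}$,
\[ \ii(V_{j_1}\mid U,V_{j_0})\le\sum_{j_0+3W\le j<j_1}\min\{1,Wq_j\}+O(W^3). \]
\end{lemma}

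\begin{proof} By \eqref{list} we may assume $j_1>j_0+3W$. Let $\calD_j$ be a $j$-cover attaining $q_j$, chosen as a function of $(U,V_{j-W})$. Let $\mathcal J$ consist of the $j\in[j_0+3W,j_1)$ with $Wq_j<1$ and $V\in\calD_j$. By Lemma \ref{chernoff}, we may assume that $\calI$ occurs and that
\[ |\mathcal J|\le2\sum_{j:\,Wq_j<1}q_j+2W^2. \]

We describe $V_{j_1}$ to a decoder who knows $(U,V_{j_0})$. First send $\mathcal J$, using at most $W+W|\mathcal J|/4$ bits. Then, for $j_0+3W\le j\le j_1$, we specify an interval $I_j\ni V$ of length $4\cdot2^{-j}$. The first one costs $3W$ bits. By \eqref{inside}, a decoder who knows $I_j$ also knows $q_j$ and $\calD_j$. If $Wq_j\ge1$ or $j\in\mathcal J$, spend one bit to halve $I_j$. Otherwise $V\in I_j\setminus\calD_j$. Since $I_j$ meets at most five grid intervals, and $\calD_j$ is a cover, this set lies in two consecutive grid intervals. So $I_{j+1}$ is free. Finally, three more bits determine $V_{j_1}$.

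The description has length at most $\sum\min\{1,Wq_j\}+O(W^3)$. Now apply \eqref{list}, for each $l\le n^2$, to the list of values described by strings of length $l$. \end{proof}

\subsection{Using the active scales} Let $G_c$ be the centred Gaussian with standard deviation $2^{-c}$. Write $\nu\oplus x$ for the translate of $\nu$ by $x$, and $\Ent$ for differential entropy. We measure the non-uniformity of $\nu$ at scale $2^{-c}$ by its \emph{deficit}
\[ \df_c(\nu):=\Ent(\nu*G_{c-1})-\Ent(\nu*G_c)=\EE\,\KL\big((\nu*G_c)\oplus\xi\,\|\,\nu*G_{c-1}\big), \]
where $\xi$ is a centred Gaussian of variance $3\cdot4^{-c}$. The deficit is non-negative, translation invariant and convex in $\nu$. It equals $1$ for point masses, so $\df_c\le1$. If $V$ has law $\nu$, then $\Ent(\nu*G_c)=H(V_c)-c+O(1)$, and therefore
\begin{equation}\label{defSum} \sum_{a-m<c\le a}\df_c(\nu)=m-H(V_a\mid V_{a-m})+O(1). \end{equation}

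A measure with one short almost-period has small deficit. This is where the structure of the real line is used.

\begin{lemma}\label{period} Let $\rho:=\nu*G_{c+1}$ and $1/(324W)\le2^c|x|\le1/W$. Then
\[ \df_c(\nu)\lesssim\epsilon:=W^2\,\dd^2(\rho,\rho\oplus x)+n^{-100}. \]
\end{lemma}

\begin{proof} Rescale so that $c=0$, and write $\calN(v,w)$ for the Gaussian with mean $v$ and variance $w$. Put $f:=\nu*G_0=\rho*\calN(0,3/4)$, $\bar f:=\nu*G_{-1}$ and $f':=\rho*\calN(0,3/8)$. Let $K_v$ be the probability measure on $x\Z$ with weights proportional to the density of $\calN(v,3/8)$. By Poisson summation, the density of $K_v*\calN(0,3/8)$ is $1+O(e^{-W^2})$ times that of $\calN(v,3/4)$, uniformly. Hence $\dd^2(f\oplus v,f'*K_v)\le n^{-100}$.

Since $\dd(f',f'\oplus jx)\le|j|\,\dd(\rho,\rho\oplus x)$ for $j\in\Z$, convexity gives
\[ \dd^2(f'*K_v,f')\lesssim(1+v^2)x^{-2}\,\dd^2(\rho,\rho\oplus x). \]
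Thus $\dd^2(f\oplus v,f')\lesssim(1+v^2)\epsilon$. As $\bar f=\EE[f\oplus\xi]$, we also have $\dd^2(\bar f,f')\lesssim\epsilon$, and so $\dd^2(f\oplus v,\bar f)\lesssim(1+v^2)\epsilon$.

Comparing Gaussian densities shows that $L:=(f\oplus v)/\bar f\le2e^{v^2/6}$. The elementary inequality $L\ln L-L+1\lesssim(1+\ln^+L)(\sqrt L-1)^2$ now gives $\KL(f\oplus v\,\|\,\bar f)\lesssim(1+v^2)^2\epsilon$. Average over $v=\xi$. \end{proof}

Fix $b,y,m$ and $a=b+y+m$ as in Proposition \ref{local}, and put
\[ q_i:=\act_i(\law(Y\mid Z_a,T,Y_{i-W})),\qquad s_j:=\act_j(\law(T\mid T_{j-W})). \]
Let $k$ be the integer with $81W\le2^k<162W$. For $a-m<c\le a$, let $\calS_c$ be the set of pairs $(i,j)$ such that
\[ b+3W\le i<b+m,\qquad y+3W\le j<y+m,\qquad i+j-c\in\{k,k+1\}, \]
and put $\Sigma(c):=\sum_{(i,j)\in\calS_c}q_is_j$. Note that $c\ge4W$ whenever $\calS_c\ne\emptyset$.

\begin{claim}\label{cover} There is an absolute constant $C$ such that, for every $R\ge1$, with probability at least $1-2n^{-10}$,
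\[ h(a,b)-h(a-m,b)\ge\sum_{a-m<c\le a}\min\{1,W^3\Sigma(c)/R\}-C(W^7m/R+1). \]
\end{claim}

\begin{proof}[Proof of claim] Let $\mathcal G$ be the part of $\calI$ where the inequality fails, and suppose that $\PP(\mathcal G)\ge n^{-10}$. Put $\QQ:=\PP(\cdot\mid\mathcal G)$. For the rest of the proof, laws, expectations and entropies refer to $\QQ$ unless marked otherwise. The variables $h$, $q_i$ and $s_j$ keep their definitions in terms of $\PP$. Since $(X,Y)$ and $T$ are independent under $\PP$,
\[ I(X,Y;T)\le\KL(\QQ\|\PP)\le W. \]

\emph{Step 1: three telescoping sums.} Fix $c$ and $(i,j)\in\calS_c$. Write
\[ \bar Y:=Y_{i-W},\qquad\hat Y:=Y_{i+2W},\qquad\bar T:=T_{j-W},\qquad\bar Z:=X+\bar TY, \]
\[ \calC:=(\bar Z_{c-3W},\bar Y,\bar T),\qquad\calF:=(Z_{c-4W},\bar Y,T). \]
We have
\begin{equation}\label{shear} Z-(T-\bar T)\bar Y=\bar Z+(T-\bar T)(Y-\bar Y). \end{equation}
The last product lies in $[0,2^{2W-c}]$, and it changes by at most $2^{-c-W}$ if $Y$ is replaced by $\hat Y$. So, by \eqref{inside}, $(\calC,T)$ determines $\calF$, and $(Z_{c+W},\calF)$ determines $\calC$. Define the following quantities, two of which we split by the chain rule:
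\begin{align*}
\omega&:=I(Z_{c+W};\hat Y\mid\calF)=I(\calC;\hat Y\mid\calF)+I(Z_{c+W};\hat Y\mid\calC,T),\\
\iota&:=I(\bar Z_{c+W},\hat Y;T\mid\calC)=I(\hat Y;T\mid\calC)+I(\bar Z_{c+W};T\mid\calC,\hat Y),\\
\eta&:=\EE\,\KL\big(\law(T_j\mid X,Y,\bar T)\,\|\,\law_\PP(T_j\mid\bar T)\big).
\end{align*}
Each is controlled by an increment of a non-negative, non-decreasing function.
\begin{itemize}
\item For fixed $c$, $\omega$ is the increment over $[i-W,i+2W]$ of the function $l\mapsto I(Z_{c+W};Y_l\mid Z_{c-4W},T)\le5W$.
\item For fixed $j$ and fixed $d:=i-c$, $\iota$ is at most the increment over $[c,c+4W]$ of $l\mapsto I(\bar Z_{l-3W},Y_{l+d-W};T\mid\bar T)\le I(X,Y;T)\le W$.
\item $\eta$ is the increment over $[j-W,j]$ of the relative entropy between the $\QQ$-law and the $\PP$-law of $(X,Y,T_l)$, which is at most $W$.
\end{itemize}
There are at most $m$ values of $c$, at most $m$ values of $j$, and at most two values of $i$ for each $(c,j)$. So $e:=\omega+\iota+\eta+n^{-100}$ satisfies
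\begin{equation}\label{tele} \sum_c\sum_{(i,j)\in\calS_c}e\lesssim W^2m. \end{equation}

\emph{Step 2: a local inequality.} Let $q_i':=\act_i(\law(Y\mid\calF))$, which depends on $c$ but not on $j$. We prove that
\begin{equation}\label{collision} \EE\big[q_i's_j\,\df_c(\law(Z\mid\calC,T))\big]\lesssim W^2e. \end{equation}
Put $\tilde q:=\act_i(\law(Y\mid\calC))$ and $\tilde s:=\act_j(\law(T\mid\calC))$. Applying \eqref{hel2} to optimal covers gives $q_i'\le2\tilde q+2d_1^2$ and $s_j\le2\tilde s+2d_2^2$, where
\[ d_1:=\dd\big(\law(Y_i\mid\calF),\law(Y_i\mid\calC)\big),\qquad d_2:=\dd\big(\law_\PP(T_j\mid\bar T),\law(T_j\mid\calC)\big). \]
Comparing with $\law(Y_i\mid\calC,T)$ and using \eqref{hel1}, we get $\EE d_1^2\le2\omega+2\iota$. Since $\calC$ is a function of $(X,Y,\bar T)$, convexity gives $\EE d_2^2\le\eta$. All the factors in \eqref{collision} lie in $[0,1]$, so it suffices to prove it with $\tilde q\tilde s$ in place of $q_i's_j$.

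Suppressing the dependence on $\calC$, write $x(T,\hat Y):=(T-\bar T)(\hat Y-\bar Y)$ and
\[ \rho_T:=\law(Z-(T-\bar T)\bar Y\mid\calC,T)*G_{c+1},\qquad\rho^{\hat Y}:=\law(\bar Z\mid\calC,\hat Y)*G_{c+1}. \]
We claim that
\begin{equation}\label{close} \EE\,\dd^2\big(\rho_T,\rho^{\hat Y}\oplus x(T,\hat Y)\big)\lesssim e. \end{equation}
To see this, compare both measures with $\law(Z-(T-\bar T)\bar Y\mid\calC,T,\hat Y)*G_{c+1}$. Perturbing a variable by $O(2^{-c-W})$ moves its smoothed conditional laws by $O(2^{-W})$ in the metric $\dd$. In the first comparison we may therefore replace $Z$ by $Z_{c+W}$, and \eqref{hel1} bounds the cost by $I(Z_{c+W};\hat Y\mid\calC,T)\le\omega$. In the second, \eqref{shear} lets us replace $Z-(T-\bar T)\bar Y$ by $\bar Z_{c+W}+x(T,\hat Y)$, and $\bar Z$ by $\bar Z_{c+W}$. The cost is then at most $I(\bar Z_{c+W};T\mid\calC,\hat Y)\le\iota$. This proves \eqref{close}. Since $I(\hat Y;T\mid\calC)\le\iota$, \eqref{hel2} shows that \eqref{close} remains true when $T$ and $\hat Y$ are sampled independently given $\calC$.

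Given $\calC$, use \eqref{couple} to choose a pair $(T^1,T^2)$ for $\law(T\mid\calC)$ at level $j$, and a pair $(Y^1,Y^2)$ for $\law(\hat Y\mid\calC)$ at level $i$. Take the two pairs and $T$ to be conditionally independent. By \eqref{close}, for $l\in\{1,2\}$, both $\rho^{Y^1}\oplus x(T^l,Y^1)$ and $\rho^{Y^2}\oplus x(T^l,Y^2)$ are close to $\rho_{T^l}$. Eliminating $\rho^{Y^2}$ by the triangle inequality, we obtain
\[ \EE\,\dd^2(\rho^{Y^1},\rho^{Y^1}\oplus x)\lesssim e,\qquad x:=(T^1-T^2)(Y^1-Y^2). \]
By \eqref{close} again, $\rho_T$ is close to a translate of $\rho^{Y^1}$, so $\EE\,\dd^2(\rho_T,\rho_T\oplus x)\lesssim e$. Given $(\calC,T)$, with probability at least $\tilde q\tilde s$ we have $2^{-i-j}\le|x|\le81\cdot2^{-i-j}$. By the choice of $k$, Lemma \ref{period} applies to every such $x$. This proves \eqref{collision}.

\emph{Step 3: comparing activities.} Fix $c$, and put $\Sigma'(c):=\sum_{(i,j)\in\calS_c}q_i's_j$. Let $\calD_i$ be an $i$-cover attaining $q_i'$, chosen as a function of $\calF=(Z_{c-4W},Y_{i-W},T)$. For $\QQ$-null values of $\calF$, let it be any $i$-cover. Put
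\[ \chi_i:=\tfrac12\,1_{\{Y\in\calD_i\}}\sum_{j:\,(i,j)\in\calS_c}s_j\in[0,1]. \]
We apply Lemma \ref{chernoff} twice. Under $\PP$, use the filtration generated by $(Z_a,T,Y_i)$. Since $\calD_i$ is a cover, the conditional expectations sum to at least $\Sigma(c)/2$. Under $\QQ$, use the filtration generated by $(Z_{c-4W},T,Y_i)$. Now they sum to $\Sigma'(c)/2$. As $\QQ\le n^{10}\PP$, we conclude that
\begin{equation}\label{compare} \QQ\big(\Sigma(c)\le4\Sigma'(c)+12W^2\big)\ge1-2n^{-90}. \end{equation}

\emph{Step 4: a stopping argument.} Fix $c$, and list $\calS_c$ in order of increasing $i$. Form the partial sums of the numbers $4W^3q_i's_j/R$, truncate them at $1$, and let $p_{ij}$ be the resulting increments. Thus
\[ 0\le p_{ij}\le4W^3q_i's_j/R,\qquad p:=\sum p_{ij}=\min\{1,4W^3\Sigma'(c)/R\}. \]
Write $\calC_{ij}$ for the variable $\calC$ attached to $(i,j)$. The weight $p_{ij}$ is a function of $(Z_{c-4W},Y_{i-W},T)$, hence of $(\calC_{ij},T)$. So is $(Y_b,T)$. Therefore, with $\delta_Z$ the point mass at $Z$,
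\[ \law(Z\mid Y_b,T)=\EE\Big[\sum p_{ij}\law(Z\mid\calC_{ij},T)+(1-p)\delta_Z\,\Big|\,Y_b,T\Big]. \]
The convexity of $\df_c$, together with \eqref{collision} and \eqref{compare}, gives
\[ \EE\,\df_c(\law(Z\mid Y_b,T))\le1-\EE\min\Big\{1,\frac{W^3\Sigma(c)}R\Big\}+O\Big(\frac{W^5}R\Big(1+\sum_{\calS_c}e\Big)+n^{-90}\Big). \]
Summing over $c$, and using \eqref{defSum} and \eqref{tele}, we get
\[ H(Z_a\mid Z_{a-m},Y_b,T)\ge\EE\sum_c\min\{1,W^3\Sigma(c)/R\}-O(W^7m/R+1). \]
By Gibbs' inequality, the left hand side is at most $\EE[h(a,b)-h(a-m,b)]$. If $C$ is large enough, this contradicts the definition of $\mathcal G$. \end{proof}

\begin{proof}[Proof of Proposition \ref{local}] By a union bound, with probability at least $1-1/n$, the following hold simultaneously: Claim \ref{cover} for all $b,y,m$ and all integers $1\le R\le n$, and Lemma \ref{code} for all $j_0,j_1$, both for $V=Y$ with $U=(Z_a,T)$, $a\le n$, and for $V=T$ with $U$ constant.

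Suppose that the hypotheses of the proposition hold, with $m\ge1$. For $3W\le i<m$ put
\[ f_1(i):=\min\{1,Wq_{b+i}\},\qquad f_2(i):=\min\{1,Ws_{y+i}\}, \]
and let $f_1,f_2$ vanish elsewhere. We have
\[ h(a,b+j)-h(a,b)=\ii(Y_{b+j}\mid Z_a,T,Y_b),\qquad g(y+j)-g(y)=\ii(T_{y+j}\mid T_y). \]
So, by Lemma \ref{code}, Proposition \ref{mann} applies with an integer $R\sim W^3(1+\sqrt{\mu m})$, and $R\le n$. In its notation, $\lambda r(z)\le W^3\Sigma(b+y+z-k-1)$ for $6W\le z<m$, and $r(z)=0$ for $z<6W$. Claim \ref{cover} now gives
\[ h(a,b)-h(a-m,b)\ge(\beta+\sigma)m-O(WR/\mu+W^7m/R+1). \]
By the choice of $R$, the error is $O(W^4(\sqrt{m/\mu}+1/\mu))$. \end{proof}

\appendix

\section{Finding many exceptional directions}

This section proves Theorem \ref{example}. The set $A$ will consist of $M\sim\sqrt{\log(1/\delta)}$ nested arithmetic progressions, as in the examples of Orponen and Ren \cite{OR}. The slopes come from rational subspaces, measured by their height in the sense of Schmidt \cite{Sc}, and generated by a variant of the Schur algorithm. Every increasing sequence of $M$ integers with a prescribed sum contributes the Szemer\'edi--Trotter number of slopes, up to a factor $C^M$. The gain comes from the number of such sequences.

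\subsection*{The set} Let $M$ be the largest even integer below $c\sqrt{\log(1/\delta)}$, where $c=c(s)$ is small. Put $m:=\lfloor\delta^{-1/2M}\rfloor$ and $\rho:=m^{-2}$. Since $m$ is much larger than $M$, we have $\delta\le\rho^M\le4\delta$. Let
\[ A:=\Big\{\frac1m\sum_{i=0}^{M-1}\rho^ix_i:x_i\in\{0,\dots,m-1\}\Big\}. \]
This is a $\delta$-separated subset of $[0,1]$ with $m^M\sim\delta^{-1/2}$ points. An interval of length $r\in[\rho^{i+1},\rho^i]$ contains $\lesssim(1+rm^{2i+1})m^{M-i-1}\lesssim r^{1/2}m^M$ of them. So $A$ is a full $(\delta,1/2)$-set.

\subsection*{The subspaces} We work in the Hilbert space of square-summable sequences $(v_0,v_1,\dots)$ with $v_i\in\R^2$. Let $S$ be the right shift, let $\Lambda$ be the group of integer sequences, and let $f_0,u_0$ be the standard basis of the zeroth copy of $\R^2$. Given angles $\theta_0,\dots,\theta_{M-1}\in[0,\pi/4)$, define
\[ e_j:=f_j\cos\theta_j+u_j\sin\theta_j,\qquad u_{j+1}:=-f_j\sin\theta_j+u_j\cos\theta_j,\qquad f_{j+1}:=Se_j. \]
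Put $V_j:=\spa(e_0,\dots,e_{j-1})$ and $V_j^+:=\spa(f_0,u_0)+SV_j$. By induction, $e_0,\dots,e_{j-1},f_j,u_j$ is an orthonormal basis of $V_j^+$, and $V_{j-1}^+=V_j+\R u_j$ for $j\ge1$.

Fix integers $0\le k_0<\dots<k_{M-1}$ with sum $k$. We choose the angles one by one, so that $V_j\cap\Lambda$ is a lattice in $V_j$, with covolume $H_j=h_0\cdots h_{j-1}$ and $4^{k_i}\le h_i<4^{k_i+1}$. Suppose that $V_j$ has been found, and put $h:=h_{j-1}$, with $h_{-1}:=1$. Then $1\le h\le4^{k_j}$.

The lattice $V_j^+\cap\Lambda$ is the orthogonal sum of $\Z^2$ and $S(V_j\cap\Lambda)$, so it also has covolume $H_j$. Hence its orthogonal projection $\Gamma_j$ to $\spa(f_j,u_j)$ is a lattice of covolume $1$. For $j\ge1$, the group $\Gamma_j\cap\R u_j$ is the projection of $V_{j-1}^+\cap\Lambda$, so it is generated by $(H_{j-1}/H_j)u_j=u_j/h$. Thus, for every $j\ge0$, $\Gamma_j$ has a basis of the form $u_j/h$, $hf_j+wu_j$.

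We choose $h_je_j$ to be a primitive vector $q(hf_j+wu_j)+pu_j/h$ with
\[ 4^{k_j}\le qh<2\cdot4^{k_j},\qquad0\le qw+p/h<qh,\qquad\gcd(p,q)=1. \]
Then $\theta_j\in[0,\pi/4)$, $4^{k_j}\le h_j<4^{k_j+1}$ and $H_{j+1}=H_jh_j$, as required. For each $q$, the integer $p$ ranges over an interval of length $qh^2$. So the number of choices is at least $\lfloor h^2\rfloor\sum_q\varphi(q)\gtrsim16^{k_j}$, where $\varphi$ is Euler's function. Altogether we obtain at least $c_0^M16^k$ sequences of vectors, with $c_0>0$ absolute. Their lengths determine $(k_j)$.

\subsection*{The slopes} For each such sequence, define
\[ \phi_M:=0,\qquad\phi_j:=\theta_j+\arctan(\rho\tan\phi_{j+1}),\qquad t:=\tan\phi_0. \]
Then $0\le\phi_j-\theta_j\le2\rho$. Let $\xi:=(\rho^i(1,t))_{i\ge0}$, $F_j:=\langle\xi,f_j\rangle$ and $U_j:=\langle\xi,u_j\rangle$. We have $(F_0,U_0)=(1,t)$ and
\[ F_{j+1}=\rho(F_j\cos\theta_j+U_j\sin\theta_j),\qquad U_{j+1}=-F_j\sin\theta_j+U_j\cos\theta_j. \]
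By induction, $U_j=F_j\tan\phi_j$ and $0<F_j\le(2\rho)^j$. Since $\xi-\rho S\xi\in\spa(f_0,u_0)$, we have $\dist(\xi,V_M^+)=\rho\dist(\xi,V_M)$. As $U_M=0$, Pythagoras' theorem gives $\dist(\xi,V_M)\le2F_M\le2(2\rho)^M$.

The points of $A+tA$ are the numbers $\langle\xi,v\rangle/m$ with $v\in\{0,\dots,m-1\}^{2M}$. Let $\Pi$ be the orthogonal projection to $V_M\subset\R^{2M}$. Since $|v|\le m\sqrt{2M}$, the vector $\Pi v$ determines $\langle\xi,v\rangle/m$ up to an error $O(2^M\sqrt M\delta)$.

The lattice $\Pi\Z^{2M}$ is dual to $V_M\cap\Z^{2M}$, so it has covolume $1/H_M$. Every point of $V_M$ lies within $\sqrt{2M}$ of it. So the Voronoi cells of our points $\Pi v$ lie in an $M$-dimensional ball of radius $2m\sqrt{2M}$, whose volume is $(O(m))^M$. Consequently, for an absolute constant $C_0$,
\begin{equation}\label{small} N(A+tA,\delta)\le C_0^M4^k\delta^{-1/2}. \end{equation}

\subsection*{Counting} Let $Q$ be a large absolute integer. We use all the sequences
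\[ k_j:=L+Qj+\epsilon_j,\qquad\epsilon_j\in\{0,\dots,Q-1\},\qquad\epsilon_j+\epsilon_{M-1-j}=Q-1. \]
There are $Q^{M/2}$ of them, they are strictly increasing, and they have a common sum $k$. Let $L$ be the largest integer for which $C_0^M4^k\le\delta^{1/2-s}$. Then $4^k\ge(4C_0)^{-M}\delta^{1/2-s}$, and hence $4^{k_j}=4^{O(QM)}m^{2s-1}$. Now $\log m\gtrsim M/c^2$ and $0<2s-1<s$. So, if $c$ is small enough, then $k_j\ge0$ and $h_j\le m^s$ for all $j$.

By \eqref{small}, each resulting slope satisfies $N(A+tA,\delta)\le\delta^{-s}$. If $Q$ is large enough, the total number of sequences of vectors is at least
\[ Q^{M/2}c_0^M16^k\ge2^M\delta^{1-2s}. \]

It remains to check that their slopes are $\delta$-separated and lie in $[0,1]$. Suppose that two sequences first differ at step $j$. The two vectors chosen at that step are non-parallel elements of the same lattice $\Gamma_j$ of covolume $1$. Hence $|\theta_j-\theta_j'|\ge m^{-2s}$, and $|\phi_j-\phi_j'|\ge m^{-2s}-2\rho\ge\rho$. The map $\phi\mapsto\arctan(\rho\tan\phi)$ has derivative at least $\rho$, so
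\[ |t-t'|\ge|\phi_0-\phi_0'|\ge\rho^{j+1}\ge\delta. \]
Finally, comparing $h_0e_0\in\Z^2$ with $(1,1)$ gives $\pi/4-\theta_0\ge1/(2m^s)\ge2\rho$, so $0\le t\le1$. This proves Theorem \ref{example}. \qed

\end{document}
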